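\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\p}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ran}{\operatorname{Ran}}

\begin{document}
\title[Stability of multi-solitons in Ward's model]{\bf Stability of multi-solitons in Ward's chiral model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all multi-solitons of Ward's integrable chiral model in $2+1$ dimensions
are orbitally stable under perturbations that are small only in the scale-invariant energy norm.
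This includes solitons with multiple poles and all harmonic two-spheres in $U(n)$.
The main tool is the dressing transformation, which identifies multi-solitons as the minimizers
of energy among data with prescribed eigenvalues of the Lax operator.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the solitons of Ward's chiral model
\begin{equation}\label{ward}
\p_t A_t-\p_x A_x-\p_y A_y=[A_t,A_y],\qquad A_\nu:=J^{-1}\p_\nu J,
\end{equation}
where $J(t,z)\in U(n)$ and $z=(x,y)\in\R^2$. Without the commutator, (\ref{ward}) is the wave map equation.
It is a semilinear wave system, locally well-posed for regular data. Rough data were treated
in \cite{BC,Cz} for the gauge-equivalent monopole equation. Smooth solutions conserve the energy
\begin{equation}\label{energy}
E=\frac12\|A(t)\|_{L^2(\R^2)}^2,\qquad A=(A_t,A_x,A_y),
\end{equation}
where $|B|^2=\tr BB^*$ for a matrix $B$. Dilations of space-time preserve both (\ref{ward}) and (\ref{energy}),
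so the model is energy-critical.

Equation (\ref{ward}) is integrable \cite{MZ,W1}. Inverse scattering was developed in \cite{DTU,FI,Vi}
for small localized data, and in \cite{Wu1,Wu2} for larger data under assumptions on the spectrum.
Ward \cite{W1} used the dressing method of Zakharov and Shabat \cite{ZS} to construct multi-solitons,
which consist of algebraically decaying lumps moving with different velocities. When poles of the dressing factor merge,
the lumps scatter nontrivially and change their size \cite{Io,W2}. Dai and Terng \cite{DT} constructed solitons with
arbitrary poles and multiplicities. The static solitons are the harmonic maps from $S^2$ to $U(n)$ studied by Uhlenbeck \cite{Uh}.

Our question is whether these solutions are stable. Since $\pi_2(U(n))=0$, they do not minimize the energy in a homotopy class,
and the usual argument for topological solitons does not apply. Their dynamics has been studied
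numerically \cite{Su} and in a moduli space approximation \cite{DM}. The closest rigorous work is that of
Dai, Terng, and Uhlenbeck \cite{DTU} and Wu \cite{Wu2}, who construct solutions containing both solitons and radiation.
To our knowledge, nonlinear stability has not been proved for any soliton of (\ref{ward}), even a single static lump.

Much more is known in one dimension. Following Merle and Vega \cite{MV} and Mizumachi and Pelinovsky \cite{MP},
Contreras and Pelinovsky \cite{CP} proved stability of multi-solitons of the cubic NLS equation. Their idea is to
remove the solitons from the perturbed solution by a dressing transformation at the perturbed eigenvalues,
and to control the small remaining solution by its conserved $L^2$ norm.
Koch and Tataru \cite{KT} extended this to rough data and multiple eigenvalues, and Killip and Vi\c{s}an \cite{KV}
gave a variational proof for the KdV equation. In two dimensions, related transformations were applied to
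the KP-II line soliton in \cite{MT,Po}.

We apply the idea of \cite{CP} to (\ref{ward}). By a \emph{multi-soliton} we mean a smooth solution
obtained from a constant by finitely many dressing transformations of finite energy (see Section \ref{sec-solitons}).
A point $\mu$ of the upper half-plane $\C_+$ is an \emph{eigenvalue} of the Cauchy data if the operator
\begin{equation}\label{L}
L(\lambda):=X_\lambda+A_x+\lambda(A_t+A_y),\qquad X_\lambda:=(1-\lambda^2)\p_x+2\lambda\p_y,
\end{equation}
has a nontrivial kernel in $\dot H^{1/2}(\R^2,\C^n)$ at $\lambda=\mu$. Eigenvalues are always counted
with the algebraic multiplicity defined in Section \ref{sec-lax}. Our main result is as follows.

\begin{theorem}\label{thm-main}
Let $J^S$ be a multi-soliton of (\ref{ward}) with eigenvalues $\mu_1,\dots,\mu_N$.
For every $\epsilon>0$ there is $\delta>0$ with the following property. Let $J$ be a smooth solution
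of (\ref{ward}) on $\I\times\R^2$, where $\I\subseteq\R$ is any interval containing $0$, and assume that
\begin{equation}\label{closeness}
\|A(0)-A^S(0)\|_{L^2(\R^2)}<\delta.
\end{equation}
Then for every $t\in\I$ there is a multi-soliton $J^{S'}$ with exactly $N$ eigenvalues $\mu_1',\dots,\mu_N'$ such that
\begin{equation}\label{bounds}
\max_{1\le j\le N}|\mu_j'-\mu_j|<\epsilon,\qquad \|A(t)-A^{S'}(t)\|_{L^2(\R^2)}<\epsilon.
\end{equation}
If $\mu_1,\dots,\mu_N$ are distinct, one can take $\mu_j'=\mu_j$.
\end{theorem}

\begin{rem}
No weighted or higher norm of the perturbation enters, and $\delta$ does not depend on $\I$.
Thus (\ref{bounds}) holds on the whole lifespan of $J$, whose length we do not study here.
The multi-soliton $J^{S'}$ may depend on $t$. Unlike \cite{CP}, we obtain no rate for $\epsilon$ in terms of $\delta$.
\end{rem}

The proof rests on a sharp lower bound for the energy, which replaces the missing topological bound. Set
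\[
e(\mu):=4\pi\,(1+|\mu|^{-2})\im\mu .
\]

\begin{theorem}\label{thm-var}
All Cauchy data of finite energy satisfy
\begin{equation}\label{trace}
E\ge\sum_{\mu} e(\mu),
\end{equation}
where the sum runs over the eigenvalues. The data belong to a multi-soliton if and only if
they have finitely many eigenvalues and equality holds in (\ref{trace}).
\end{theorem}

For $N=1$, the solitons with a given eigenvalue form a single orbit under translations, dilations, and the maps
$J\mapsto gJh$ with $g,h\in U(n)$. In this case Theorem \ref{thm-main} gives stability modulo the symmetries of the equation.

By Uhlenbeck's factorization theorem \cite{Uh}, every harmonic map $S^2\to U(n)$ is obtained from a constant
by dressing transformations at $\mu=i$. If its energy is $8\pi N$, then $i$ is an eigenvalue of multiplicity $N$,
and nearby solutions remain close to the multi-solitons with $N$ eigenvalues near $i$.

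Two difficulties do not occur in \cite{CP}. First, eigenvalues may be multiple, so we have to count how many of them one
dressing transformation removes. We show that the same integer governs the change of multiplicity and the change of energy.
For harmonic maps, the energy formula is due to Valli \cite{Va}; for energies of some time-dependent solitons, see \cite{DP,IM}.
Second, lumps can live on unrelated scales, and direct estimates of the dressing factors as in \cite{CP} are not available to us.
We use instead the plan of \cite{KV}: a perturbation determinant is split along a profile decomposition,
and the profiles are then reassembled into one multi-soliton.

Section 2 defines the multiplicity of eigenvalues. Section 3 studies the dressing transformation on the energy space,
and Section 4 adds the time variable. In Section 5 we prove Theorem \ref{thm-var} and glue multi-solitons together.
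Section 6 describes data that almost attain equality in (\ref{trace}). Theorem \ref{thm-main} is proved in Section 7.

\section{Eigenvalues of the Lax operator}\label{sec-lax}

We write $\p_\pm=\p_t\pm\p_y$ and $A_\pm=A_t\pm A_y$, and similarly for other indexed quantities.
Because $A=J^{-1}dJ$ is flat, (\ref{ward}) is equivalent to $\p_-A_+=\p_xA_x$. This in turn says that the operators
\begin{equation}\label{lax}
M_1(\lambda):=\p_x+A_x-\lambda\p_-,\qquad M_2(\lambda):=\p_++A_+-\lambda\p_x
\end{equation}
commute for all $\lambda$. Note that $L=M_1+\lambda M_2$.

The energy space $\E$ consists of the pairs $u=(J,A_t)$ with $J\in H^1_{\rm loc}(\R^2,U(n))$, $\nabla J\in L^2$,
and $A_t\in L^2(\R^2,\mathfrak u(n))$. A map of $\R^2$ into a compact manifold with gradient in $L^2$
is an $H^1$ map on the sphere $\R^2\cup\{\infty\}$. By the density theorem of Schoen and Uhlenbeck \cite{SU}, it can be
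\emph{approximated} by smooth maps that are constant near infinity, in the sense that the maps converge almost everywhere and
their gradients converge in $L^2$. In particular, for every $u\in\E$, the field $A$ is an $L^2$ limit of smooth compactly supported fields of
other data in $\E$.

Let $H=\dot H^{1/2}(\R^2,\C^n)$ and $H'=\dot H^{-1/2}(\R^2,\C^n)$, so that
$\dot W^{1,4/3}\subset H\subset L^4$ and $L^{4/3}\subset H'$. We have
\begin{align}
\|\Phi f\|_H&\le C(\|\Phi\|_{L^\infty}+\|\nabla\Phi\|_{L^2})\|f\|_H,\label{mult-1}\\
\|Bf\|_{H'}&\le C\||\nabla|^{-1/2}B\|_{L^4}\|f\|_H\le C\|B\|_{L^2}\|f\|_H.\label{mult-2}
\end{align}
Bound (\ref{mult-1}) follows by interpolation between $L^4$ and $\dot W^{1,4/3}$, and it holds on $H'$ by duality.
Bound (\ref{mult-2}) is dual to the fractional Leibniz rule
$\||\nabla|^{1/2}(fg)\|_{L^{4/3}}\le C\|f\|_H\|g\|_H$, see \cite{GO}.

For $\lambda\in\C_+$, the symbol $\sigma_\lambda(\xi)=(1-\lambda^2)\xi_1+2\lambda\xi_2$ is a real-linear map $\R^2\to\C$ with
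Jacobian $2(1+|\lambda|^2)\im\lambda>0$. Hence $X_\lambda:H\to H'$ is invertible. It is a constant multiple of $\p_{\bar w}$
for the positively oriented complex coordinate $w=2\lambda x-(1-\lambda^2)y$. Let
\[
K_u(\lambda):=X_\lambda^{-1}(A_x+\lambda A_+),\qquad L(\lambda)=X_\lambda(I+K_u(\lambda)).
\]

We denote the Schatten classes by $\Sch_p$ and use the following facts from \cite[Chapter 9]{Si}.
The regularized determinant $\det_4(I+K)$ is holomorphic on $\Sch_4$, is Lipschitz on bounded sets, and vanishes exactly when $I+K$ is not invertible.
For $\|K\|_{\Sch_4}<1$,
\begin{equation}\label{series}
\log{\det}_4(I+K)=\sum_{l\ge4}\frac{(-1)^{l-1}}{l}\tr K^l .
\end{equation}

\begin{prop}\label{prop-det}
For $u\in\E$, the function $D_u(\lambda):=\det_4(I+K_u(\lambda))$ is holomorphic in $\C_+$, and its zeros are the eigenvalues of $u$.
It is invariant under translations and dilations of $u$. On sets of bounded energy, $D_u(\lambda)$ is bounded and
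Lipschitz in $A\in L^2$, locally uniformly in $\lambda$, and it tends to $1$ uniformly as $\im\lambda\to\infty$.
\end{prop}

\begin{proof}
Give $H$ the equivalent norm $\||\sigma_\lambda|^{1/2}\hat f\|_{L^2}$, which does not affect determinants or traces.
Then $K_u(\lambda)$ has the singular values of $g(-i\nabla)Bg(-i\nabla)$ on $L^2$, where
$g=|\sigma_\lambda|^{-1/2}$ and $B=A_x+\lambda A_+$. Cwikel's inequality \cite[Theorem 4.2]{Si} bounds
$f(z)g(-i\nabla)$ in weak $\Sch_4$, hence in $\Sch_8$, by $C\|f\|_{L^4}\|g\|_{L^{4,\infty}}$. Take $f=|B|^{1/2}$.
The value of the Jacobian gives $\|g\|_{L^{4,\infty}}^4=C((1+|\lambda|^2)\im\lambda)^{-1}$, so that
\begin{equation}\label{cwikel}
\|K_u(\lambda)\|_{\Sch_4}\le C(\im\lambda)^{-1/2}\|A\|_{L^2}.
\end{equation}
The operator $K_u(\lambda)$ is linear in $A$ and holomorphic in $\lambda$. Translations and dilations act on it by similarity.
All assertions follow.
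\end{proof}

The proof also shows that multiplication by an $L^2$ function is compact from $H$ to $H'$.
We define the multiplicity $m_u(\mu)$ as the order of vanishing of $D_u$ at $\mu$. Since
$D_u'/D_u=\tr[((I+K_u)^{-1}-I+K_u-K_u^2)K_u']$, integration over a small circle around $\mu$ gives
\begin{equation}\label{GS}
m_u(\mu)=\frac{1}{2\pi i}\tr\oint L(\lambda)^{-1}L'(\lambda)\,d\lambda .
\end{equation}
By Gohberg and Sigal \cite{GS}, this expression is additive under products of holomorphic Fredholm families.
It vanishes for invertible families, and for matrices it is the order of the zero of the determinant.

\section{Dressing transformation on the energy space}

In what follows, a \emph{projection} is a map $\Pi$ from $\R^2$ to the orthogonal projections of $\C^n$ with $\nabla\Pi\in L^2$.
We put $\Pi^\perp=I-\Pi$ and $p_\nu=\Pi^\perp\p_\nu\Pi$, so that $\p_\nu\Pi=p_\nu+p_\nu^*$. With $\langle f,g\rangle=\tr fg^*$, let
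\[
d(\Pi):=\frac1\pi\int_{\R^2}\im\langle p_x,p_y\rangle\,dz .
\]
If $\Pi$ is smooth on the sphere, this is the Chern--Weil formula for the degree of the bundle $\ran\Pi$.
For example, $d=-1$ for the line spanned by $(1,x+iy)$.

\begin{prop}\label{prop-index}
For $\mu\in\C_+$, the operator $\Pi X_\mu\Pi:\Pi H\to\Pi H'$ is Fredholm of index $d(\Pi)$.
Moreover, $d(J\Pi J^{-1})=d(\Pi)$ if $J$ is unitary and $\nabla J\in L^2$.
\end{prop}

\begin{proof}
The operator $T=\Pi X_\mu\Pi+\Pi^\perp X_\mu\Pi^\perp$ commutes with $\Pi$. It is Fredholm, because $X_\mu-T$
is multiplication by $(\Pi^\perp-\Pi)(X_\mu\Pi)\in L^2$.

Suppose first that $\Pi$ is smooth and constant near infinity. Then $\Pi X_\mu\Pi$ makes $V=\ran\Pi$ a holomorphic bundle
$\bigoplus_j\mathcal O(a_j)$ over the Riemann sphere. The kernels of this operator and of its transpose consist of the holomorphic sections of
$V$ and $V^*$, respectively, that vanish at infinity. The index is therefore $\sum_j(a_j)_+-\sum_j(-a_j)_+=\deg V$.

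In general, choose a bounded $W:H'\to H$ such that $I-WT$ and $I-TW$ have finite rank. Then
\begin{equation}\label{lefschetz}
\operatorname{ind}(\Pi X_\mu\Pi)=\tr\Pi(I-WT)-\tr\Pi(I-TW).
\end{equation}
Indeed, this is clear if $W$ is a generalized inverse commuting with $\Pi$, and the right side is unaffected by
finite rank changes of $W$. Approximate $\Pi$ by smooth projections $\Pi_k$, constant near infinity. Then $\Delta_k=T_k-T\to0$ in norm.
Also $\Pi_k\to\Pi$ strongly on $H$ and $H'$, by (\ref{mult-1}) and convergence on the dense subspaces $\dot W^{1,4/3}$ and $L^{4/3}$.
For $W_k=(I+W\Delta_k)^{-1}W$ we have
\[
I-W_kT_k=(I+W\Delta_k)^{-1}(I-WT),\qquad I-T_kW_k=(I-TW)(I+\Delta_kW)^{-1}.
\]
Hence the traces in (\ref{lefschetz}) converge, and the index equals $\lim d(\Pi_k)=d(\Pi)$.
The last assertion holds because $J^{-1}X_\mu J-X_\mu$ is compact.
\end{proof}

Let $u\in\E$ and $\mu\in\C_+$. We call $\Pi$ \emph{admissible} for $u$ at $\mu$ if $\Pi^\perp L(\mu)\Pi=0$.
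Put $P_\nu=p_\nu+\Pi^\perp A_\nu\Pi$. For any choice of $p_t$, the operator $\Pi^\perp L(\lambda)\Pi$ is multiplication by
\begin{equation}\label{block}
(P_x-\lambda p_-)+\lambda(P_+-\lambda p_x).
\end{equation}
We define $p_t:=p_y+\mu^{-1}P_x$ and $\p_t\Pi:=p_t+p_t^*$. Admissibility then takes the form
\begin{equation}\label{adm}
P_x=\mu p_-,\qquad P_+=\mu p_x .
\end{equation}
With $\omega=\bar\mu/\mu\neq1$ and $R=\Pi^\perp+\omega\Pi$, the \emph{dressing transformation} $u\mapsto\tilde u$ is given by
\begin{equation}\label{dress}
\tilde J=JR,\qquad \tilde A_\nu=R^{-1}A_\nu R+R^{-1}\p_\nu R,\qquad \nu=t,x,y.
\end{equation}
The associated dressing factor is
\begin{equation}\label{chi}
\chi(\lambda)=\chi[\mu,\Pi](\lambda):=\Pi^\perp+b(\lambda)\Pi,\qquad b(\lambda):=\frac{\lambda-\mu}{\lambda-\bar\mu}.
\end{equation}

\begin{prop}\label{prop-dress}
Let $\Pi$ be admissible for $u\in\E$ at $\mu$, and let $d=d(\Pi)$. Then $\tilde u\in\E$, $\tilde L=\chi L\chi^{-1}$, and
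\begin{equation}\label{change}
E(\tilde u)=E(u)-d\,e(\mu),\qquad m_{\tilde u}(\mu)=m_u(\mu)-d .
\end{equation}
Multiplicities at all other points of $\C_+$ are unchanged. The projection $\Pi^\perp$ is admissible for $\tilde u$ at $\mu$,
and it transforms $\tilde u$ into $(\omega J,A_t)$.
\end{prop}

\begin{proof}
\underline{Step 1: The Lax operator.}
By (\ref{dress}), $\tilde A_\nu$ is skew-Hermitian, lies in $L^2$, and has the same diagonal blocks as $A_\nu$ with respect to $\Pi$. Moreover,
\begin{equation}\label{offdiag}
\Pi^\perp A_\nu\Pi=P_\nu-p_\nu,\qquad \Pi^\perp\tilde A_\nu\Pi=\omega P_\nu-p_\nu .
\end{equation}
From (\ref{block}) and (\ref{adm}) we get
\[
\Pi^\perp L\Pi=-(\lambda-\mu)(p_-+\lambda p_x),\qquad \Pi^\perp\tilde L\Pi=-(\lambda-\bar\mu)(p_-+\lambda p_x).
\]
The block $\Pi L(\lambda)\Pi^\perp$ is minus the pointwise adjoint of $\Pi^\perp L(\bar\lambda)\Pi$, and likewise for $\tilde L$.
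Thus the two off-diagonal blocks are multiplied by $b^{-1}$ and $b$, which means that $\tilde L=\chi L\chi^{-1}$.
In particular $\Pi\tilde L(\mu)\Pi^\perp=0$. Since $\chi[\mu,\Pi^\perp]\chi[\mu,\Pi]=b$ is scalar,
dressing $\tilde u$ by $\Pi^\perp$ restores $L$, hence $A_+$, and it sends $\tilde J$ to $\omega J$.

\underline{Step 2: The energy.}
By (\ref{offdiag}), $|A_\nu|^2-|\tilde A_\nu|^2=4\re[(\omega-1)\langle P_\nu,p_\nu\rangle]$. By (\ref{adm}),
\begin{align*}
2\sum_{\nu=t,x,y}\langle P_\nu,p_\nu\rangle&=2\langle P_x,p_x\rangle+\langle P_+,p_+\rangle+\langle P_-,p_-\rangle\\
&=\mu\bigl(\langle p_-,p_x\rangle+\langle p_x,p_+\rangle\bigr)+\bar\mu^{-1}\bigl(\langle P_-,P_x\rangle+\langle P_x,P_+\rangle\bigr).
\end{align*}
We have $(\omega-1)\mu=-2i\im\mu$ and $(\omega-1)\bar\mu^{-1}=-2i|\mu|^{-2}\im\mu$. Therefore
\[
E(u)-E(\tilde u)=4\im\mu\int_{\R^2}\bigl(\im\langle p_x,p_y\rangle+|\mu|^{-2}\im\langle P_x,P_y\rangle\bigr)\,dz .
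\]
For the projection $J\Pi J^{-1}$, the role of $p_\nu$ is played by $JP_\nu J^{-1}$. By Proposition \ref{prop-index}, both
$\im\langle p_x,p_y\rangle$ and $\im\langle P_x,P_y\rangle$ have integral $\pi d$. This proves the first identity in (\ref{change}).

\underline{Step 3: The multiplicities.}
On $\C_+\setminus\{\mu\}$, the factor $\chi$ is holomorphic and invertible on $H$ and $H'$, so (\ref{GS}) is unchanged there.
Let $L_1$ and $L_2$ be the diagonal blocks of $L(\mu)$ on $\Pi H$ and $\Pi^\perp H$. Their indices are $d$ and $-d$.
Split the domain of $L_j$ as $H_j\oplus F_j$ with $F_j=\ker L_j$, and its target as $H_j'\oplus F_j'$ with $H_j'=\ran L_j$.

Both $L(\mu)$ and $\tilde L(\mu)$ are block triangular with diagonal $(L_1,L_2)$. Hence the compressions of $L(\lambda)$ and $\tilde L(\lambda)$
to maps $H_1\oplus H_2\to H_1'\oplus H_2'$ are invertible for $\lambda$ near $\mu$. The corresponding Schur complements
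\[
\Sigma(\lambda),\ \tilde\Sigma(\lambda):F_1\oplus F_2\to F_1'\oplus F_2'
\]
are holomorphic square matrices. By (\ref{GS}), their determinants vanish at $\mu$ to orders $m_u(\mu)$ and $m_{\tilde u}(\mu)$.
The factor $\chi$ acts by a scalar on each summand, so $\tilde\Sigma=\operatorname{diag}(b,1)\,\Sigma\,\operatorname{diag}(b^{-1},1)$. Thus
\[
\det\tilde\Sigma=b^{\dim F_1'-\dim F_1}\det\Sigma=b^{-d}\det\Sigma ,
\]
which is the second identity in (\ref{change}).
\end{proof}

Next we show that the multiplicity of any eigenvalue can be lowered.

\begin{prop}\label{prop-remove}
If $\mu$ is an eigenvalue of $u\in\E$, then there is a projection $\Pi$ of rank one, admissible at $\mu$, with $d(\Pi)\ge1$.
\end{prop}

\begin{proof}
If $A$ is smooth and compactly supported, $L(\mu)$ defines a holomorphic bundle over the Riemann sphere.
An eigenfunction lies in $L^4$, so it is a holomorphic section vanishing at infinity. It spans a holomorphic line subbundle, whose
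degree is the number of its zeros and is thus at least one. We let $\Pi$ project onto this subbundle.

In general, approximate $u$ by such data $u_k$. By Proposition \ref{prop-det} and Hurwitz's theorem, they have eigenvalues $\mu_k\to\mu$.
The corresponding $\Pi_k$ give $E(\tilde u_k)\le E(u_k)-e(\mu_k)$. Since $(\omega_k-1)\Pi_k=J_k^{-1}\tilde J_k-I$,
the gradients $\nabla\Pi_k$ are bounded in $L^2$. Along a subsequence, $\Pi_k\to\Pi$ almost everywhere and $\nabla\Pi_k\rightharpoonup\nabla\Pi$.
The admissibility condition and the formula for $\tilde A$ are linear in $(A,\nabla\Pi)$, with coefficients polynomial in $\Pi$.
Hence $\Pi$ is admissible for $u$ at $\mu$, and $\tilde A_k\rightharpoonup\tilde A$ in $L^2$.
It follows that $E(\tilde u)\le E(u)-e(\mu)$, and (\ref{change}) gives $d(\Pi)\ge1$.
\end{proof}

\begin{prop}\label{prop-reg}
Let $u\in\E$ be smooth and let $\Pi$ be admissible at $\mu$. Then $\Pi$ is smooth, and $\ran\Pi$ is locally spanned by solutions of $L(\mu)s=0$.
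If also $|z|A\in L^4$, then $\Pi$ has a limit at infinity and $|z|\tilde A\in L^4$.
\end{prop}

\begin{proof}
Use the coordinate $w$ near a finite point and $1/w$ near infinity. Up to a scalar factor, $L(\mu)$ becomes $\bar\p+B$ with $B\in L^4$;
at infinity this is the condition $|z|A\in L^4$. On a small disc, the contraction principle gives an invertible matrix solution $g\in W^{1,4}$ of
$\bar\p g+Bg=0$, which is smooth where $B$ is.

The orthogonal projection $Q$ onto $g^{-1}\ran\Pi$ belongs to $H^1$. Admissibility says that $\bar\p(g^{-1}\Pi)$ takes values in $\ran Q$,
so $Q^\perp\bar\p Q=0$. Hence $\bar\p Q=Q\bar\p Q$ and $Q\p Q=0$, and
\[
\p\bar\p Q=\p(Q\bar\p Q)-\bar\p(Q\p Q)=\p Q\,\bar\p Q-\bar\p Q\,\p Q .
\]
The entries on the right are sums of Jacobians of $H^1$ functions, so $Q$ is continuous by Wente's lemma \cite{We}.
In an affine chart of the Grassmannian, $Q^\perp\bar\p Q=0$ is the Cauchy--Riemann equation. Thus $\ran Q$ is holomorphic, and
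$\ran\Pi=g\ran Q$ is as regular as $g$. At infinity this gives continuity of $\Pi$ and $|z|\nabla\Pi\in L^4$.
Finally, $|\tilde A|\le C(|A|+|\nabla\Pi|)$.
\end{proof}

\section{Time evolution and conservation of eigenvalues}

From now on, a \emph{solution} is a smooth solution of (\ref{ward}) on $\I\times\R^2$ with finite energy at $t=0$. It satisfies
\begin{equation}\label{local-energy}
\tfrac12\p_t|A|^2=\p_x\langle A_t,A_x\rangle+\p_y\langle A_t,A_y\rangle .
\end{equation}
The flux is bounded by the density $\frac12|A|^2$, so integration over cones shows that $E$ is finite and constant on $\I$.
We write $u(t)\in\E$ for the data at time $t$.

A smooth projection-valued function $\Pi$ on $\I\times\R^2$ is \emph{admissible for the solution} $J$ at $\mu$ if $\nabla\Pi(0)\in L^2$ and
$\Pi^\perp M_j(\mu)\Pi=0$ for $j=1,2$. These two equations are exactly (\ref{adm}), now with $p_t=\Pi^\perp\p_t\Pi$.
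In particular, the time derivative defined in Section 3 agrees with the actual one.
The transport argument below was used in \cite{DTU} to prove that the holomorphic type of the bundle defined by $L(\mu)$ is conserved.

\begin{prop}\label{prop-time}
Let $J$ be a solution. Every projection admissible for $u(0)$ at $\mu$ extends to a projection admissible for $J$.
If $\Pi$ is admissible for $J$, then $\tilde J=JR$ is a solution with Lax pair $\chi M_j\chi^{-1}$, its data $\tilde u(t)$ are
obtained by dressing $u(t)$ with $\Pi(t)$, and $d(\Pi(t))$ is constant.
\end{prop}

\begin{proof}
Consider
\[
Y:=\frac{M_2(\mu)-\bar\mu M_1(\mu)}{1+|\mu|^2}=\p_t+v\cdot\nabla+\frac{A_+-\bar\mu A_x}{1+|\mu|^2},\qquad
v:=\frac{(-2\re\mu,\,1-|\mu|^2)}{1+|\mu|^2}.
\]
Since $v$ is real, $Ys=0$ is a linear ordinary differential equation along straight lines. We use it to transport $\ran\Pi(0)$, which
is smooth by Proposition \ref{prop-reg}. Take a local frame of $\ran\Pi(0)$ with $L(\mu)s=0$ and extend it by $Ys=0$.
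As $Y$ commutes with $L(\mu)$, we have $L(\mu)s=0$ for all $t$. Hence $M_1(\mu)s=M_2(\mu)s=0$, and the extension is admissible.

For any admissible $\Pi$, we have $\Pi^\perp M_1\Pi=-(\lambda-\mu)p_-$ and $\Pi^\perp M_2\Pi=-(\lambda-\mu)p_x$.
As in Step 1 of Proposition \ref{prop-dress}, the operators (\ref{lax}) for $\tilde J$ are $\chi M_j\chi^{-1}$.
They commute, so $\tilde J$ solves (\ref{ward}). Its energy is finite at $t=0$, hence constant.
From $(\omega-1)\Pi=J^{-1}\tilde J-I$ we obtain $\nabla\Pi(t)\in L^2$ for all $t$, so Proposition \ref{prop-dress} applies at each time.
It gives $d(\Pi(t))=(E(J)-E(\tilde J))/e(\mu)$.
\end{proof}

\begin{corollary}\label{cor-conserved}
For every solution and every $\mu\in\C_+$, the multiplicity $m_{u(t)}(\mu)$ is independent of $t$.
\end{corollary}

\begin{proof}
Since the initial time is arbitrary, it suffices to show that $m_{u(t)}(\mu)\ge m_{u(0)}(\mu)$. We use induction on $m_{u(0)}(\mu)$,
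the case of zero being trivial. Otherwise, Propositions \ref{prop-remove} and \ref{prop-time} give a dressing with $d\ge1$.
By (\ref{change}) and the induction hypothesis for $\tilde J$,
\[
m_{u(t)}(\mu)=m_{\tilde u(t)}(\mu)+d\ge m_{\tilde u(0)}(\mu)+d=m_{u(0)}(\mu).\qedhere
\]
\end{proof}

\section{Construction and gluing of multi-solitons}\label{sec-solitons}

A \emph{product} with \emph{nodes} $\zeta_1,\dots,\zeta_\ell\in\C_+$, not necessarily distinct, is an expression
\[
\psi=\chi[\zeta_\ell,\Pi_\ell]\cdots\chi[\zeta_1,\Pi_1].
\]
We call it a \emph{chain} if each $\Pi_j$ is admissible at $\zeta_j$ for the solution $J_{j-1}$ on $\R\times\R^2$, where $J_0=I$ and
$J_j$ is the dressing of $J_{j-1}$ by $\Pi_j$. Since $R=\chi(0)^{-1}$, we have $J_\ell=\psi(0)^{-1}$.
The \emph{multi-solitons} are the solutions $g\psi(0)^{-1}$, where $\psi$ is a chain and $g\in U(n)$.
By Proposition \ref{prop-dress}, all eigenvalues of a multi-soliton are among its nodes.
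By Proposition \ref{prop-reg} and induction, each $\Pi_j(0,z)$ has a limit as $|z|\to\infty$.

\begin{proof}[Proof of Theorem \ref{thm-var}]
Fix finitely many points of $\C_+$. By Propositions \ref{prop-dress} and \ref{prop-remove}, finitely many dressings
reduce the multiplicities at these points to zero. They lower the energy by $\sum m_u(\mu)e(\mu)$, summed over the chosen points.
The remaining energy is nonnegative, which proves (\ref{trace}).

By (\ref{change}), the difference of the two sides of (\ref{trace}) is invariant under dressing. It vanishes for constants, hence for multi-solitons.
Conversely, let $u$ have finitely many eigenvalues and give equality in (\ref{trace}). Removing all eigenvalues leaves data of zero energy, that is, a constant.
Reverse these dressings by Proposition \ref{prop-dress} and extend them in time, one after another, by Proposition \ref{prop-time}.
This shows that $u$ belongs to a multi-soliton, whose nodes are eigenvalues of $u$.
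\end{proof}

If $u$ has a single simple eigenvalue $\mu$, one step with $d=1$ suffices, and we find
\[
J=g(\Pi^\perp+\omega\Pi),\qquad \ran\Pi^\perp=\C\,(c_1\bar w+c_2),\qquad w=2\mu x-(1-\mu^2)y+(1+\mu^2)t,
\]
with linearly independent $c_1,c_2\in\C^n$. This is Ward's lump, moving with velocity $v$. After a translation and a dilation,
$c_1$ and $c_2$ can be taken orthonormal, so these solutions form one orbit of the symmetry group.

The next result is the permutability theorem for dressing factors; compare \cite{DT}. We include a proof in the form that we need.

\begin{prop}\label{prop-bianchi}
Let $\psi$ and $\psi'$ be products with no common node. There is a product $\psi\vee\psi'$, whose nodes are those of $\psi'$ followed by those of $\psi$,
with the following properties.
\begin{itemize}
\item[(i)] Its projections are smooth functions of the projections of $\psi$ and $\psi'$.
\item[(ii)] If $\psi$ or $\psi'$ is a scalar function of $\lambda$, then $\psi\vee\psi'=\psi\psi'$.
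\item[(iii)] If $\psi$ and $\psi'$ are chains, then so is $\psi\vee\psi'$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\chi=\chi[\zeta,\Pi]$ and $\chi'=\chi[\zeta',\Pi']$ with $\zeta\ne\zeta'$. Define $\hat\chi=\chi[\zeta,\hat\Pi]$ and $\hat\chi'=\chi[\zeta',\hat\Pi']$ by
\[
\ran\hat\Pi=\chi'(\zeta)\ran\Pi,\qquad \ran\hat\Pi'=\chi(\zeta')\ran\Pi' .
\]
The residues at $\zeta$ of $\hat\chi\chi'\chi^{-1}$ and of its inverse are multiples of $\hat\Pi^\perp\chi'(\zeta)\Pi$ and
$\Pi^\perp\chi'(\zeta)^{-1}\hat\Pi$, which vanish. With the same argument at $\zeta'$, we see that $G=\hat\chi\chi'(\hat\chi'\chi)^{-1}$
and $G^{-1}$ have no poles in $\C_+$. Since $G(\bar\lambda)^*=G(\lambda)^{-1}$ and $G(\infty)=I$, Liouville's theorem gives
$\hat\chi\chi'=\hat\chi'\chi$.

Suppose that $\Pi$ and $\Pi'$ are admissible for the same solution. Then $\hat\Pi$ is admissible for the solution dressed by $\Pi'$, because
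$\chi'(\zeta)$ intertwines the two Lax pairs at $\zeta$. The same holds with the roles exchanged.

Applying this construction to each cell of a rectangular array with sides $\psi$ and $\psi'$, we obtain
$\psi\vee\psi':=\hat\psi\psi'=\hat\psi'\psi$, where $\hat\psi$ has the nodes of $\psi$ and $\hat\psi'$ those of $\psi'$.
This proves (i) and (iii). If $\psi$ is scalar, then $\psi^{-1}\hat\psi=\hat\psi'\psi'^{-1}$. The two sides have no common pole, so both equal $I$.
The case of scalar $\psi'$ is symmetric, and (ii) follows.
\end{proof}

For $\tau=(r,z_0)\in(0,\infty)\times\R^2$, let $(\tau f)(z)=r^{-1}f((z-z_0)/r)$. This is a unitary operator on $L^2$.
Two sequences $\tau_k=(r_k,z_k)$ and $\tau_k'=(r_k',z_k')$ are \emph{orthogonal} if
\[
\frac{r_k}{r_k'}+\frac{r_k'}{r_k}+\frac{|z_k-z_k'|}{r_k}\to\infty .
\]
We write $A[S]$ for the field $A$ of a multi-soliton $S$ at $t=0$.

\begin{prop}\label{prop-glue}
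Let $S^1,\dots,S^q$ be multi-solitons with pairwise disjoint sets of nodes, and let $\tau_k^1,\dots,\tau_k^q$ be pairwise orthogonal.
Along a subsequence, there are multi-solitons $S_k$, with nodes among those of $S^1,\dots,S^q$, such that
\[
\Bigl\|A[S_k]-\sum_{i=1}^q\tau_k^iA[S^i]\Bigr\|_{L^2}\to0 .
\]
\end{prop}

\begin{proof}
Let $\Theta^i$ be the list of projections in the chain of $S^i$, and let $\p=(\p_t,\nabla)$. All estimates are at $t=0$.
We use induction on $q$, and prove in addition that the chain of $S_k$ has nodes and ranks independent of $k$, and that
its list of projections $\Xi_k$ satisfies
\begin{equation}\label{pointwise}
|\p\Xi_k|\le C\sum_{i=1}^q\tau_k^i|\p\Theta^i| .
\end{equation}
For $q=1$ we translate and dilate $S^1$.

For $q>1$, pass to a subsequence and relabel so that $r_k^q$ is the smallest scale. By symmetry, we may assume that $\tau_k^q$ is the identity.
Let $S_k'$ and $\Xi_k'$ be given by the induction hypothesis for $S^1,\dots,S^{q-1}$. For $i<q$ we have $r_k^i\ge1$ and $r_k^i+|z_k^i|\to\infty$.
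Thus, by (\ref{pointwise}), $\p\Xi_k'$ is bounded in $L^2$ and tends to zero in $L^2_{\rm loc}$. By Poincar\'e's inequality,
a subsequence of $\Xi_k'$ converges almost everywhere to a constant $\Xi^0$. Let $\Theta^\infty$ be the limit of $\Theta^q$ at infinity.

Regard the chains of $S^q$ and $S_k'$ as functions $\psi(\Theta)$ and $\psi'(\Xi)$ of their lists of projections.
If $\Theta^\infty=(\Pi_1,\dots,\Pi_\ell)$, set
\[
\gamma=\chi[\zeta_1,\Pi_1^\perp]\cdots\chi[\zeta_\ell,\Pi_\ell^\perp],
\]
so that $\psi(\Theta^\infty)\gamma$ is scalar. In the same way, choose a constant product $\gamma'$ such that $\psi'(\Xi^0)\gamma'$ is scalar.
Constant projections are admissible for constant solutions and keep them constant. Hence $\psi(\Theta^q)\gamma$ and $\psi'(\Xi_k')\gamma'$ are chains.
Define
\[
F(\Theta,\Xi):=\bigl[(\psi(\Theta)\gamma)\vee(\psi'(\Xi)\gamma')\bigr](0)^{-1},\qquad S_k:=F(\Theta^q,\Xi_k').
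\]
By Proposition \ref{prop-bianchi}, $F$ is a smooth function on a compact product of Grassmannians, and $S_k$ is a multi-soliton satisfying (\ref{pointwise}).
By part (ii) of that proposition, there are constants $g,g'\in U(n)$ such that, for all $\Theta$ and $\Xi$,
\[
F(\Theta,\Xi^0)=g\,\psi(\Theta)(0)^{-1},\qquad F(\Theta^\infty,\Xi)=g'\,\psi'(\Xi)(0)^{-1}.
\]
Now $A[S_k]=F^{-1}F_\Theta\,\p\Theta^q+F^{-1}F_\Xi\,\p\Xi_k'$. If we replace $\Xi_k'$ by $\Xi^0$ in the first coefficient,
the first term becomes $A[S^q]$. If we replace $\Theta^q$ by $\Theta^\infty$ in the second coefficient, the second term becomes $A[S_k']$. Therefore
\[
\bigl|A[S_k]-A[S^q]-A[S_k']\bigr|\le C|\Xi_k'-\Xi^0|\,|\p\Theta^q|+C|\Theta^q-\Theta^\infty|\,|\p\Xi_k'| .
\]
The first term tends to zero in $L^2$ by dominated convergence. So does the second, because $\Theta^q-\Theta^\infty$ vanishes at infinity,
while $\p\Xi_k'$ is bounded in $L^2$ and tends to zero in $L^2_{\rm loc}$.
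\end{proof}

Common nodes can be separated by a small Lorentz boost.

\begin{prop}\label{prop-boost}
Let $S$ be a multi-soliton with nodes $\zeta_j$. For real $\kappa$ near $1$ there is a multi-soliton $S^\kappa$ with nodes $\kappa\zeta_j$
such that $A[S^\kappa]\to A[S]$ in $L^2$ as $\kappa\to1$.
\end{prop}

\begin{proof}
Compose all $J_j$ and $\Pi_j$ in the chain with the map that fixes $x$ and sends $t\pm y$ to $\kappa^{\pm1}(t\pm y)$.
This multiplies $A_\pm$, $p_\pm$, and $P_\pm$ by $\kappa^{\pm1}$. It therefore preserves (\ref{ward}) and replaces $\mu$ by $\kappa\mu$ in (\ref{adm}).
The new initial plane corresponds to $t=cy$, where $c=(\kappa^2-1)/(\kappa^2+1)$. For $|c|\le\frac12$, integrate (\ref{local-energy})
between this plane and $t=0$, within the region $|z|>\rho+|t|$. This gives
\[
\int_{|z|>2\rho}|A(cy,z)|^2\,dz\le2\int_{|z|>\rho}|A(0,z)|^2\,dz
\]
for each $J_j$. Hence the boosted solutions have finite energy, and the boosted projections form a chain.
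The tails of $A[S^\kappa]$ are uniformly small, and convergence on bounded sets follows from smoothness.
\end{proof}

\section{Analysis of minimizing sequences}

Let $u_k\in\E$ have bounded energy. By Proposition \ref{prop-det} and Montel's theorem, along a subsequence $E(u_k)$ converges and $D_{u_k}$
converges locally uniformly to a holomorphic function $D\not\equiv0$. Let $Z(D)$ be the sum of $e(\mu)$ over the zeros of $D$, with multiplicity.
Hurwitz's theorem and (\ref{trace}) give
\begin{equation}\label{limit-trace}
Z(D)\le\lim E(u_k).
\end{equation}
We call the sequence \emph{minimizing} if $D$ has finitely many zeros and equality holds in (\ref{limit-trace}).

\begin{prop}\label{prop-profiles}
Let $u_k$ be a minimizing sequence. There are multi-solitons $S^1,\dots,S^q$, each with nodes among its own eigenvalues,
and pairwise orthogonal $\tau_k^1,\dots,\tau_k^q$ such that, along a subsequence,
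\begin{equation}\label{decomposition}
\Bigl\|A_k-\sum_{i=1}^q\tau_k^iA[S^i]\Bigr\|_{L^2}\to0 .
\end{equation}
Taken together and with multiplicity, the eigenvalues of $S^1,\dots,S^q$ are the zeros of $D$.
\end{prop}

\begin{proof}
If $D$ has no zeros, then $E(u_k)\to0$ and we take $q=0$. Assume that $D$ has a zero. We pass to subsequences without further mention.

\underline{Step 1: A nonzero profile.}
The data $u_k$ have eigenvalues $\mu_k$ converging in $\C_+$, and $\|K_{u_k}(\mu_k)\|\ge1$. By (\ref{mult-2}), the sequence
$|\nabla|^{-1/2}A_k$, which is bounded in $\dot H^{1/2}$, does not tend to zero in $L^4$.
By G\'erard's theorem \cite{Ge}, such a sequence has a nonzero weak limit after translations and dilations.
Thus $(\tau_k^1)^{-1}A_k\rightharpoonup A^1\ne0$ in $L^2$ for some $\tau_k^1$.

Until Step 3 we assume, by symmetry, that $\tau_k^1$ is the identity. We may also assume that $J_k\to J^1$ almost everywhere, so that
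$A^1$ is the field of $u^1=(J^1,A_t^1)\in\E$. Put $G_k=J_k^{-1}J^1$ and define $u_k'\in\E$ by
\[
J_k'=G_k^{-1},\qquad A_k'=A_k-G_kA^1G_k^{-1}.
\]
The spatial components of $A_k'$ are indeed $J_k'^{-1}\nabla J_k'$. Since $G_k\to I$ almost everywhere, $A_k'=A_k-A^1+o(1)$ in $L^2$.
Hence $A_k'\rightharpoonup0$ and
\begin{equation}\label{split-energy}
\lim E(u_k)=E(u^1)+\lim E(u_k').
\end{equation}

\underline{Step 2: Splitting of the determinant.}
Let $D^{\rm rem}$ be the limit of $D_{u_k'}$. We claim that
\begin{equation}\label{split-det}
D=D_{u^1}D^{\rm rem}.
\end{equation}
By analyticity, it suffices to consider $\im\lambda$ so large that, by (\ref{cwikel}), the operators $K=K_{u^1}(\lambda)$ and $K_k=K_{u_k'}(\lambda)$
have $\Sch_4$ norm at most $\frac14$. We have $K_{u_k}(\lambda)=K+K_k+o(1)$ in $\Sch_4$.

For $f\in C_c^\infty$, the functions $A_k'f$ have a fixed compact support and tend to zero weakly in $L^2$, hence strongly in $H'$.
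Thus $K_k\to0$ strongly. Approximating $K$ in $\Sch_4$ by finite rank operators, we find that $K_kK\to0$ in $\Sch_2$.
Every word containing both $K$ and $K_k$ contains $K_kK$ after a cyclic permutation. Therefore
\[
\tr(K+K_k)^l-\tr K^l-\tr K_k^l\to0,\qquad l\ge4 .
\]
Each of these traces is at most $2^{-l}$ in modulus, and (\ref{split-det}) follows from (\ref{series}).

By (\ref{split-energy}) and (\ref{split-det}),
\[
\bigl[E(u^1)-Z(D_{u^1})\bigr]+\bigl[\lim E(u_k')-Z(D^{\rm rem})\bigr]=0 .
\]
Both brackets are nonnegative, so both vanish. By Theorem \ref{thm-var} and its proof, $u^1$ belongs to a multi-soliton $S^1$
with nodes among its eigenvalues. It has at least one eigenvalue, because $E(u^1)>0$.
The sequence $u_k'$ is minimizing, and $D^{\rm rem}$ has fewer zeros than $D$.

\underline{Step 3: Iteration.}
We repeat the argument for $u_k'$. After finitely many steps no zeros remain, the energy of the remainder tends to zero, and (\ref{decomposition}) holds.

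To check orthogonality, put $B_k^j=A_k-\sum_{i\le j}\tau_k^iA[S^i]$. By construction,
\[
(\tau_k^j)^{-1}B_k^{j}\rightharpoonup0,\qquad (\tau_k^j)^{-1}B_k^{j-1}\rightharpoonup A[S^j]\ne0 .
\]
We may assume that, for each pair $i<j$, either $\tau_k^i$ and $\tau_k^j$ are orthogonal or the parameters of $(\tau_k^j)^{-1}\tau_k^i$ converge.
Suppose that the second case occurs for some $j$, and take the largest such $i<j$. Then
\[
(\tau_k^j)^{-1}B_k^{j-1}=(\tau_k^j)^{-1}B_k^i-\sum_{i<l<j}(\tau_k^j)^{-1}\tau_k^lA[S^l]\rightharpoonup0,
\]
which is a contradiction.
\end{proof}

\section{Orbital stability in the energy norm}

We now prove Theorem \ref{thm-main}. If it fails for some $\epsilon>0$, there are solutions $J_k$ and times $t_k$
such that $A_k(0)\to A^S(0)$ in $L^2$, while the conclusion fails for $J_k$ at $t_k$.

Let $D_S$ be the determinant of $J^S$ at $t=0$. By Proposition \ref{prop-det}, $D_{u_k(0)}\to D_S$.
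Along a subsequence, $D_{u_k(t_k)}$ converges to some $D\not\equiv0$. By Corollary \ref{cor-conserved}, $D_{u_k(t_k)}$ and $D_{u_k(0)}$
have the same zeros with the same multiplicities. Hurwitz's theorem then shows that the zeros of $D$ are $\mu_1,\dots,\mu_N$.
Conservation of energy and Theorem \ref{thm-var} give
\[
E(u_k(t_k))=E(u_k(0))\to E(J^S)=\sum_{j=1}^Ne(\mu_j)=Z(D).
\]
Thus $u_k(t_k)$ is a minimizing sequence, and Proposition \ref{prop-profiles} decomposes it into multi-solitons $S^1,\dots,S^q$
with nodes in $\{\mu_1,\dots,\mu_N\}$.

Fix a positive integer $l$. By Proposition \ref{prop-boost}, we can boost $S^1,\dots,S^q$ so that their sets of nodes become pairwise disjoint,
each node moves by less than $1/l$, and the fields $A[S^i]$ change in $L^2$ by less than $1/l$ in total.
If $\mu_1,\dots,\mu_N$ are distinct, the sets of nodes are already disjoint and we do not boost.
Proposition \ref{prop-glue} and (\ref{decomposition}) now give an index $k_l\ge l$ and a multi-soliton $S_l$ with
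\[
\|A_{k_l}(t_{k_l})-A[S_l]\|_{L^2}<2/l .
\]

By Proposition \ref{prop-det}, the determinants of $S_l$ converge to $D$ as $l\to\infty$. Every eigenvalue of $S_l$ is a node, so it lies within $1/l$ of
$\{\mu_1,\dots,\mu_N\}$. By Hurwitz's theorem, for large $l$ the multi-soliton $S_l$ has exactly $N$ eigenvalues, and they converge to $\mu_1,\dots,\mu_N$.
In the case of distinct $\mu_j$ they are equal to $\mu_1,\dots,\mu_N$. Translating $S_l$ in time by $t_{k_l}$, we obtain for large $l$ a multi-soliton
that satisfies the conclusion of the theorem for $J_{k_l}$ at $t_{k_l}$. This contradiction proves Theorem \ref{thm-main}. \qed

\begin{thebibliography}{99}

\bibitem{BC} N. Bournaveas and T. Candy, Local well-posedness for the space-time monopole equation in Lorenz gauge, arXiv:1110.6342.

\bibitem{CP} A. Contreras and D.E. Pelinovsky, Stability of multi-solitons in the cubic NLS equation, J. Hyperbolic Differ. Equ. {\bf 11} (2014), 329--353.

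\bibitem{Cz} M. Czubak, Local wellposedness for the $2+1$ dimensional monopole equation, Anal. PDE {\bf 3} (2010), 151--174.

\bibitem{DT} B. Dai and C.-L. Terng, B\"acklund transformations, Ward solitons, and unitons, J. Differential Geom. {\bf 75} (2007), 57--108.

\bibitem{DTU} B. Dai, C.-L. Terng, and K. Uhlenbeck, On the space-time monopole equation, arXiv:math/0602607.

\bibitem{DM} M. Dunajski and N.S. Manton, Reduced dynamics of Ward solitons, arXiv:hep-th/0411068.

\bibitem{DP} M. Dunajski and P. Plansangkate, Topology and energy of time-dependent unitons, Proc. R. Soc. A {\bf 463} (2007), 945--959.

\bibitem{FI} A.S. Fokas and T. Ioannidou, The inverse spectral theory for the Ward equation and for the $2+1$ chiral model, arXiv:hep-th/9806035.

\bibitem{Ge} P. G\'erard, Description du d\'efaut de compacit\'e de l'injection de Sobolev, ESAIM Control Optim. Calc. Var. {\bf 3} (1998), 213--233.

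\bibitem{GS} I.C. Gohberg and E.I. Sigal, An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e, Math. USSR Sb. {\bf 13} (1971), 603--625.

\bibitem{GO} L. Grafakos and S. Oh, The Kato--Ponce inequality, Comm. Partial Differential Equations {\bf 39} (2014), 1128--1157.

\bibitem{Io} T. Ioannidou, Soliton solutions and nontrivial scattering in an integrable chiral model in $(2+1)$ dimensions, arXiv:hep-th/9604126.

\bibitem{IM} T. Ioannidou and N.S. Manton, The energy of scattering solitons in the Ward model, arXiv:hep-th/0409168.

\bibitem{KV} R. Killip and M. Vi\c{s}an, Orbital stability of KdV multisolitons in $H^{-1}$, Comm. Math. Phys. {\bf 389} (2022), 1445--1473.

\bibitem{KT} H. Koch and D. Tataru, Multisolitons for the cubic NLS in 1-d and their stability, Publ. Math. IH\'ES {\bf 139} (2024), 155--270.

\bibitem{MZ} S.V. Manakov and V.E. Zakharov, Three-dimensional model of relativistic-invariant field theory, integrable by the inverse scattering transform, Lett. Math. Phys. {\bf 5} (1981), 247--253.

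\bibitem{MV} F. Merle and L. Vega, $L^2$ stability of solitons for KdV equation, Int. Math. Res. Not. (2003), 735--753.

\bibitem{MP} T. Mizumachi and D. Pelinovsky, B\"acklund transformation and $L^2$-stability of NLS solitons, Int. Math. Res. Not. (2012), 2034--2067.

\bibitem{MT} T. Mizumachi and N. Tzvetkov, Stability of the line soliton of the KP-II equation under periodic transverse perturbations, Math. Ann. {\bf 352} (2012), 659--690.

\bibitem{Po} L. Pompili, On the B\"acklund transform and the stability of the line soliton of the KP-II equation on $\R^2$, arXiv:2412.12530.

\bibitem{SU} R. Schoen and K. Uhlenbeck, Boundary regularity and the Dirichlet problem for harmonic maps, J. Differential Geom. {\bf 18} (1983), 253--268.

\bibitem{Si} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., AMS, Providence, 2005.

\bibitem{Su} P.M. Sutcliffe, Nontrivial soliton scattering in an integrable chiral model in $(2+1)$ dimensions, J. Math. Phys. {\bf 33} (1992), 2269--2278.

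\bibitem{Uh} K. Uhlenbeck, Harmonic maps into Lie groups (classical solutions of the chiral model), J. Differential Geom. {\bf 30} (1989), 1--50.

\bibitem{Va} G. Valli, On the energy spectrum of harmonic 2-spheres in unitary groups, Topology {\bf 27} (1988), 129--136.

\bibitem{Vi} J. Villarroel, The inverse problem for Ward's system, Stud. Appl. Math. {\bf 83} (1990), 211--222.

\bibitem{W1} R.S. Ward, Soliton solutions in an integrable chiral model in $2+1$ dimensions, J. Math. Phys. {\bf 29} (1988), 386--389.

\bibitem{W2} R.S. Ward, Nontrivial scattering of localized solitons in a $(2+1)$-dimensional integrable system, Phys. Lett. A {\bf 208} (1995), 203--208.

\bibitem{We} H.C. Wente, An existence theorem for surfaces of constant mean curvature, J. Math. Anal. Appl. {\bf 26} (1969), 318--344.

\bibitem{Wu1} D. Wu, The Cauchy problem of the Ward equation, arXiv:0806.0204.

\bibitem{Wu2} D. Wu, The Cauchy problem of the Ward equation with mixed scattering data, arXiv:0806.0444.

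\bibitem{ZS} V.E. Zakharov and A.B. Shabat, Integration of nonlinear equations of mathematical physics by the method of inverse scattering. II, Funct. Anal. Appl. {\bf 13} (1979), 166--174.

\end{thebibliography}

\end{document}
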